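# Heegaard gradient and open books

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a cover of a finite volume hyperbolic 3–orbifold, whose degree is large compared with its Heegaard genus, fibers over a 1–orbifold after removing a possibly empty link of very short geodesics. The threshold does not depend on the orbifold: for a splitting of genus $g$ and width at most $w$, degree $g\exp(w^C)$ suffices, with $C$ universal. This generalizes a theorem of Maher, in which the orbifold is closed and fixed.

## 1 Introduction

Lackenby [La] showed that Heegaard splittings of sufficiently regular covers of a hyperbolic 3–manifold can detect fibrations. Maher [Ma] removed the regularity assumption. He proved that if a sequence of covers of a fixed closed hyperbolic 3–orbifold has splittings of bounded width and Heegaard gradient zero, then almost all of them contain an embedded virtual fiber, drawn from a finite list. Renard [Re] made this effective for closed manifolds: a cover of degree $d$ and Heegaard genus $g$ fibers once $k\,g\log g\le\log\log d$. Her constant $k$ tends to infinity as the volume of the base grows or its injectivity radius shrinks. Biringer and Souto [BS] have related results for rank, also assuming a lower bound on injectivity radius.

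Here we remove all dependence on the base, and allow it to have cusps. A Heegaard splitting has *width at most $w$* if its handles can be reordered, as in Scharlemann–Thompson [ST], so that every component of every thick surface has genus at most $w$. One may always take $w$ to be the genus. We write $I^*$ for the interval with mirrored endpoints.

**Theorem 1.1.** *There is a universal constant $C$ with the following property. Let $X=\mathbb H^3/\Gamma$ be an orientable hyperbolic 3–orbifold of finite volume, and let $M\to X$ be a connected manifold cover of degree $d$. Suppose $M$ has a Heegaard splitting of genus $g$ and width at most $w$, where $w\ge2$. If*
$$d\ \ge\ g\exp(w^C),$$
*then there is a possibly empty link $B\subset M$ of closed geodesics such that:*

1. *$M-B$ fibers over $S^1$ or $I^*$, with fiber $F$ satisfying $-\chi(F)\le 2w-2$.*
2. *Every component of $B$ has length at most $\exp(w^C)/d$.*
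3. *The normalizer in $\Gamma$ of the image of $\pi_1F$ has index at most $\exp(w^C)$. If $B$ is empty, $F$ is a fiber of a cover of $X$ of degree at most $\exp(w^C)$.*

Thus $M$ is an open book, in a generalized sense, with binding $B$. Maher's theorem is the case of the next corollary in which all the $X_i$ are the same closed orbifold.

**Corollary 1.2.** *Let $M_i\to X_i$ be covers as above, of degree $d_i$, with splittings of genus $g_i$ and bounded width. Suppose $g_i/d_i\to0$ and $d_i\,\mathrm{systole}(M_i)\to\infty$. Then all but finitely many $M_i$ fiber over $S^1$ or $I^*$. If $X_i$ is independent of $i$, the systole condition is automatic, and the fiber groups lie in finitely many conjugacy classes.*

*Proof.* By (2), $B$ is eventually empty. A fixed orbifold has finitely many covers of any given degree, and each has finitely many fibers of a given Euler characteristic. So (3) gives the last claim. ∎

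The link $B$ cannot be omitted. For $n\ge4$, the $n$–fold cyclic branched cover of the figure eight knot has Heegaard genus two and covers a hyperbolic orbifold with degree $n$. When $3\nmid n$ its first homology has odd order, so it fibers over neither $S^1$ nor $I^*$.

The bound in (3) has the right form, up to the value of $C$.

**Proposition 1.3.** *There is $c>0$ such that, for infinitely many $w$, some closed $X$ has covers of Heegaard genus at most $w$ and arbitrarily large degree for which the index in (3) is at least $w^{cw}$.*

*Proof.* We use an idea of Gilman [Gi]. For $n\ge5$, fix generators $a,b$ of $A_n$ and a cyclic permutation $s$ of the set $A_n$. The triples $(a,b,y)$ define epimorphisms from a free group onto $A_n$ with distinct kernels. By Hall [Ha] their product is onto, so there is a word $v$ with $v(a,b,y)=(s^{-1}(y))^{-1}s(y)$ for all $y$. The Nielsen transformation $(a,b,x,y)\mapsto(a,b,y,x\,v(a,b,y))$ permutes the $n!/2$ tuples $(a,b,s^{-1}(y),y)$ cyclically.

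Realize it on a genus four handlebody with boundary $S$. Every coset of a finite index subgroup of the mapping class group contains a pseudo-Anosov map. So some pseudo-Anosov map of $S$ moves the kernel of an epimorphism $\pi_1S\to A_n$ in an orbit of length $n!/2$. Let $X$ be its mapping torus.

The preimage of a point stabilizer has at least $n!/2$ conjugates in $\pi_1X$. It is the fiber group of arbitrarily long cyclic covers of a fixed bundle, all of Heegaard genus at most $w=6n+3$. In a long one $B$ is empty, and any least area fiber of genus at most $w$ misses a copy of the given fiber, so is parallel to it. ∎

We do not determine the optimal threshold. In particular, we leave open whether $\exp(w^C)$ can be replaced by $w^{Cw}$ throughout Theorem 1.1.

### 1.1 Background

The overall strategy is Maher's: sweep out $M$ by small surfaces, find two parallel ones which lie over $X$ in the same way, and glue them together. When $X$ varies, the pigeonhole step fails. A surface can pass through a deep Margulis tube and emerge anywhere along it, so there is no uniform bound on the number of ways it can lie over $X$. Subsurfaces move independently along the tubes, as in Minsky's model manifolds [Mi]. The main new step, Lemmas 4.5 and 4.6, shows that a subsurface nearly determines where along an adjacent tube it stops moving.

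Our sweepouts are a discrete version of the mean convex foliations of Colding and Gabai [CoG]. The proof of Lemma 2.4 follows the Pitts–Rubinstein scheme, as completed by Ketover, Liokumovich and Song [KLS]. The use of finite covers in Lemma 2.5 is adapted from topological censorship [EGP].

### 1.2 Outline of the proof

In Section 2 we cut a Dehn filling of $M$ into regions of small volume, most of which are products, along surfaces with controlled curvature. In Section 3 we simplify the intersections of these surfaces with the deep tubes. This gives a long product region $P$, whose vertical boundary lies on the tubes that will form the binding, and in which every other tube is comparatively short-lived.

In Section 4 we start from each preimage in $P$ of a basepoint of $X$, and grow a subsurface. We push it upwards until an adjacent tube ends, and there attach the piece on the other side. We show that a definite proportion of the starting points give the same result in $X$. After at most $3w$ steps the subsurface is a whole level of $P$, and we can cut and reglue.

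## 2 Nested sweepouts

From now on a quantity is *bounded* if it is at most $w^C$, and *moderate* if it is at most $\exp(w^C)$, for some universal $C$. Constants in $O(\cdot)$ are universal.

Fix $\mu<1/100$ so that $100\mu$ is a Margulis constant for $\mathbb H^3$, allowing torsion. The *thin set* consists of the points moved at most $\mu$ by an element of $\Gamma$ of order at least seven, possibly infinite. Two such elements of a discrete elementary group have the same fixed points at infinity. So the components of the thin set are horoballs and metric tubes, at least $40\mu$ apart.

Let $C_0\ge100$ be a universal constant, to be fixed after Lemma 3.3. Remove from $\mathbb H^3$ the interiors of the horoballs, and of those tubes whose meridians are longer than $C_0w$. Call the result $\Omega$, and let $M_0\subset M$ and $X_0\subset X$ be its images. The boundary of $M_0$ consists of flat tori of injectivity radius at least $\mu/2$, with embedded collars of definite width.

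**Lemma 2.1.** *If $y\in\Omega$, then a ball of radius $r$ in $\mathbb H^3$ contains $\gamma y$ for at most $w^Ce^{2r}$ elements $\gamma\in\Gamma$. In particular, balls of radius $\mu/2$ in $M_0$ have volume at least $w^{-C}$.*

*Proof.* The point $y$ is within $O(\log w)$ of a point $y'$ outside the interior of the thin set. The elements moving $y'$ less than $\mu$ have order at most six, and generate a group with an abelian subgroup of index $O(1)$. This subgroup has $O(1)$ elements of order at most six. Comparing elements in the same coset shows that $O(1)$ elements move $y'$ less than $\mu/2$. A volume comparison gives the result. ∎

Fill the cusps of $M$ along very long slopes to obtain a closed manifold $\bar M$. Deep in each cusp, interpolate between the cusp metric and that of a hyperbolic tube. The resulting metric is locally as close to hyperbolic as we like, and in particular has curvature less than $-1/2$.

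Let $\mathcal T=\bar M-\operatorname{int}M_0$. Its components, called *tubes*, are metric neighbourhoods of simple closed geodesics, with meridians longer than $C_0w$. Those which replace cusps are *artificial*.

**Proposition 2.2.** *There is a closed two-sided embedded surface $\Sigma\subset\bar M$, with second fundamental form $O(1)$, whose components have genus at most $w$. Each complementary region has volume $O(w)$, and its boundary has area, total genus and number of components $O(w)$. All but $O(gw)$ of the regions are products.*

For the proof, perturb the metric slightly so that it is bumpy [Wh]. By Gauss–Bonnet, minimal surfaces of genus at most $w$ have negative Euler characteristic and area $O(w)$. By compactness and bumpiness, only finitely many of them are embedded.

Say that a connected surface, not a sphere, is *derived from* a surface $H$ if it is isotopic to a component of the result of compressing $H$ zero or more times. We use the Simon–Smith min-max theorem in the following form.

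**Theorem 2.3** ([Ke], [KLS, §6]). *Let $N$ be a compact orientable irreducible 3–manifold with a bumpy metric of negative curvature, whose boundary is empty or strictly stable minimal. Let $H$ be a strongly irreducible Heegaard surface of $N$, taken parallel to $\partial_+N$ if $N$ is a compression body. Then the interior of $N$ contains a closed connected embedded minimal surface which either is derived from $H$, or is one-sided with the boundary of its regular neighbourhood derived from $H$.*

For a compression body $W$, put $e(W)=\chi(\partial_-W)-\chi(\partial_+W)$. A surface derived from $\partial_+W$ cuts $W$ into two compression bodies, and $e$ is additive under this operation. If $W$ has genus at least two and is not a product, then $e(W)\ge2$.

**Lemma 2.4.** *There are disjoint minimal surfaces, $O(g)$ of them one-sided, which cut $\bar M$ into compression bodies $W$ of genus at most $w$ with $\sum e(W)=O(gw)$. For each $W$, the surface $\partial_+W$ is unstable, and no minimal surface in the interior is derived from it.*

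*Proof.* Untelescope the splitting further in $\bar M$. By [ST], incompressible surfaces cut $\bar M$ into at most $2g$ manifolds with strongly irreducible Heegaard surfaces of genus at most $w$. Keep one surface from each parallel class and make it least area [FHS]; it may then double cover a one-sided surface. Cutting leaves at most $2g$ manifolds $N$ with strictly stable boundary, each with such a Heegaard surface $H$.

By Casson–Gordon [CaG], once $H$ has been compressed to one side it is incompressible to the other. So a surface derived from $H$ bounds a compression body $K$, and $H$ remains a strongly irreducible Heegaard surface of $N-K$. Unless the derived surface is $H$ itself, it is incompressible in $N-K$.

As long as $N$ is not a compression body and its interior contains a stable minimal surface derived from $H$, cut off the corresponding $K$. This process stops. If $N$ is still not a compression body, apply Theorem 2.3. If the resulting surface is one-sided or isotopic to $H$, cutting along it gives compression bodies. Otherwise it is unstable, and we minimize its area in $N-K$ [MSY]. The minimizer is not a two-sided interior surface, since the process has stopped. It is not in $\partial N$, since $N\not\cong K$. So it is one-sided, and cuts $N$ into a copy of $K$.

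We now have compression bodies with $\sum e=O(gw)$. Continue cutting each $W$ along interior minimal surfaces derived from $\partial_+W$ for as long as possible. By Theorem 2.3, each final $W$ has an unstable boundary component. If this lies in $\partial_-W$, minimizing its area must give another boundary component. Then $W$ is a product, and we exchange its ends. ∎

The next lemma removes one layer from a compression body. Mean curvature is the sum of the principal curvatures, and is positive on the boundary of a ball.

**Lemma 2.5.** *Let $K\subset W$ be a union of compression bodies with $\partial_-K$ minimal. Let $h\colon K\to(0,1]$ be smooth, and less than the mean curvature along $S=\partial_+K$. Then $S$ can be compressed in $K$ to a possibly empty surface $S'$, which is a stable surface of prescribed mean curvature $h$. The region $U$ between them satisfies $\int_Uh\le\operatorname{area}(S)$.*

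*Proof.* Call a region containing $\partial_-K$ *trapped* if its frontier is smooth with mean curvature at most $h$. By Andersson–Metzger [AM, §7], the union of all trapped regions is empty or has a smooth stable frontier $S'$ of mean curvature $h$. (Their initial data tensor is taken to be $-h/2$ times the metric.) The Gauss curvature of $S'$ is at most $-1/4$, so it has no spheres or tori. Let $U$ be the closure of the complement of this union, and $U'$ a component of $U$.

Take any connected finite regular cover $\hat U\to U'$, and let $S^1,\dots,S^m$ be the components of the preimage of $S$. Attach external collars to $\hat U$. Among sets containing the collar of $S^a$ and missing the other collars, let $V_a$ be the smallest minimizer of
$$\operatorname{perimeter}(V)+\int_{V\cap\hat U}h .$$
The boundary of $\hat U$ is a barrier for this problem. So the frontier of $V_a$ is smooth, with mean curvature $h$ as the boundary of the complement.

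Since $h>0$, comparison with $V_a-V_b$ and $V_b-V_a$ shows that the $V_a$ have disjoint interiors. By the maximum principle their closures are disjoint. Their union descends to $U'$, and its complement there could be added to the trapped region. Hence the $V_a$ fill $\hat U$, so $m=1$ and $V_1\supset\hat U$. Comparing $V_1$ with the collar alone gives the inequality.

Thus $S\cap U'$ is connected, and its fundamental group surjects onto every finite quotient of $\pi_1U'$. The double of $U'$ along $S\cap U'$ has residually finite fundamental group [He2], so, as in [LN], the map $\pi_1(S\cap U')\to\pi_1U'$ is onto. Since $U'$ has no boundary spheres, it is a compression body with positive boundary $S\cap U'$. ∎

*Proof of Proposition 2.2.* Take $W$ from Lemma 2.4. Push $\partial_+W$ slightly inwards, using the first Jacobi eigenfunction, to a surface $S_0$ of small positive mean curvature.

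Given $S_n$, choose $0<\eta_n<1/(n+1)$ less than its mean curvature. Choose $h_n\colon\bar M\to[\eta_n,1]$ with $C^3$ norm $O(1)$, equal to $\eta_n$ within distance $1/2$ of $S_n$, and equal to $1$ beyond distance $1$. Lemma 2.5 gives $S_{n+1}$, of area $O(w)$ by Gauss–Bonnet.

The unit neighbourhood of $S_n$ has volume $O(w)$ by the Heintze–Karcher inequality. The inequality in Lemma 2.5 then shows that the region between $S_n$ and $S_{n+1}$ has volume $O(w)$. For $n\ge1$ the second fundamental form of $S_n$ is $O(1)$. Otherwise, blowing up in the universal cover would give a non-flat complete two-sided stable minimal surface in $\mathbb R^3$.

Suppose no $S_n$ is empty. As they are nested, they converge in the Hausdorff metric, so eventually $S_{n+1}$ has mean curvature $\eta_n$. They therefore converge as graphs to a minimal surface, whose components are derived from $\partial_+W$. By Lemma 2.4 the limit lies in $\partial_-W$. So we may stop at some $S_n$ which is empty or lies in a thin collar of $\partial_-W$.

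Let $\Sigma$ be the union of the surfaces $S_1,S_2,\dots$ constructed in all the $W$. Each complementary region is a component of a layer, or is formed from at most two first layers or thin collars by gluing along one minimal surface. Additivity of $e$ gives the bound on the number of non-products. ∎

We now return to the unperturbed metric.

## 3 Sweepouts and Margulis tubes

We next simplify $\Sigma\cap\mathcal T$ and extract a long product region. The following is a version of Maher's $\epsilon$–diameter.

**Definition 3.1** (Size). The *size* of a subset of $M_0$ is the least number of balls of radius $\mu$, in the path metric of $M_0$, which cover it.

A connected set of bounded size has bounded diameter. If it lies in $\partial M_0$, this also holds in the flat metric. A set of bounded diameter has moderate size. By Lemma 2.1, a region of bounded volume whose frontier has bounded size itself has bounded size.

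Choose a generic $x\in\Omega$. The $d$ images of $\Gamma x$ in $M_0$ are the *marked points*, and $\nu(S)$ is the number of them in a set $S$. If $S\cap M_0$ has bounded size, then $\nu(S)$ is bounded.

**Definition 3.2** (Stack). Let $P\cong F\times[0,n]$ be a submanifold of $\bar M$, where $F$ is compact, connected and orientable, $0<-\chi(F)\le2w-2$, and $\partial_vP=\partial F\times[0,n]$ lies in $\partial\mathcal T$. For integers $s,t,u$, write $F_t=F\times t$ and $P_{s,u}=F\times[s,u]$. These $F_t$ are the *levels*, and the $P_{t,t+1}$ are the *slabs*. We call $P$ a *stack* if:

* Each level is a union of *pieces*, which are the components of its intersection with $M_0$, and *necks*, which are annuli properly embedded in $\mathcal T$ and interior to the level.
* Each piece has negative Euler characteristic and bounded diameter in its own path metric. Its boundary curves have bounded length and are essential in $\bar M$.
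* Each slab meets $M_0$ in a set of bounded size.
* No artificial tube is contained in $P$.

The implicit constants are those provided by Proposition 3.6 below.

**Lemma 3.3.** *After an $O(1)$–bilipschitz isotopy, $\Sigma$ is transverse to $\partial\mathcal T$, and each component $S$ of $\Sigma$ meets $\partial\mathcal T$ in $O(w)$ curves of total length at most $C_1w$, where $C_1$ is independent of $C_0$. Moreover $S\cap M_0$ has bounded size, and its components have bounded intrinsic diameter.*

*Proof.* We use Thurston's jiggling argument. Since $\Sigma$ is embedded with curvature $O(1)$, its tangent planes at points $O(\eta)$ apart differ by $O(\sqrt\eta)$. Triangulate $\partial\mathcal T$ by uniformly fat triangles of diameter about $\eta$. Move the vertices one at a time, by a small fraction of $\eta$, so that each edge near $\Sigma$ makes a definite angle with the nearby tangent planes. This is possible because each vertex need only avoid thin neighbourhoods of $O(1)$ planes.

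For a small universal $\eta$, each resulting geodesic triangle meets each nearby sheet of $S$ in at most one short arc. Each sheet has definite area, so there are $O(w)$ arcs. A bilipschitz isotopy along normal lines carries the polyhedral tori back to $\partial\mathcal T$.

Now take a $\mu$–separated set in the path metric of $S\cap M_0$. Only $O(w)$ of its points are within $\mu/4$ of the boundary. The others are centres of disjoint balls of area at least $w^{-C}$, by the curvature bound and Lemma 2.1. So the set has bounded cardinality. ∎

Fix $C_0>C_1$. Then no curve of $\Sigma\cap\partial\mathcal T$ is a meridian.

A *surgery* on a surface is a compression along a disc whose interior misses the surface, and whose boundary may be inessential. It transfers a neighbourhood of the disc from one complementary region to another. So each region has a well-defined, possibly disconnected, descendant. In the next lemma we ignore spheres, cap off spherical boundary components of regions, and discard any resulting 3–spheres.

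**Lemma 3.4.** *Let $F_0,\dots,F_n$ be parallel closed surfaces of genus at most $w$, and let $R_t$ be the product between $F_t$ and $F_{t+1}$. After any sequence of surgeries and isotopies of their union, at most $w^{O(w)}$ of the $R_t$ fail to be products.*

*Proof.* Allow the surfaces to be disconnected, and induct on $c=c(F_t)$, the sum of $2\,\mathrm{genus}-1$ over the components. Essential surgeries decrease $c$. An inessential surgery along a disc in a compression body changes neither adjacent region, under our conventions.

Let $F_m$ be a surface which never undergoes an essential surgery or, failing that, the last to undergo its first one. Until that moment, each $R_t$ is a union of compression bodies whose positive boundary is the end nearer $F_m$. Indeed, negative boundaries are incompressible. So an essential surgery cuts one region along a disc and attaches a 2–handle to the negative boundary of the next, and this preserves the description.

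It follows that $c(F_t)$ is monotone on each side of $m$, and changes across each non-product region. So there are at most $2c$ non-products. Just after the surgery on $F_m$, if there is one, there are at most $2c+2$. The remaining regions form at most $2c+3$ runs of products, each with smaller $c$. Apply induction to each run. ∎

**Lemma 3.5.** *Let $V\subset\bar M$ be a compact connected region whose fundamental group has trivial or cyclic image. Then $\operatorname{vol}V\le\operatorname{area}\partial V$. If $V\subset M_0$ meets a tube in an annulus essential in $\bar M$, that annulus may be omitted from $\partial V$.*

*Proof.* Lift $V$ to the universal cover, or to the cover for a maximal cyclic subgroup. The distance to a point, or to the closed geodesic, has Laplacian at least $1$. Apply the divergence theorem. In the second case the flux through the annulus is negative. ∎

**Proposition 3.6.** *There is a moderate $D_0$ such that, if $d\ge gD_0$, there is a stack with $\nu(P)\ge d/(gD_0)$.*

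*Proof.* Modify $\Sigma$ in four steps.

1. Surger along the discs in $\partial\mathcal T$ bounded by inessential curves, innermost first. A disc of perimeter $s$ in a flat torus has area at most $s^2$ and intrinsic diameter at most $s$. So the parts in $M_0$ of the descendants of any component of $\Sigma$ still have bounded area, size and intrinsic diameter. The remaining curves are not meridians, so they are essential in $\bar M$.
2. Compress inside $\mathcal T$ as far as possible. Then $\Sigma\cap\mathcal T$ consists of spheres and annuli.
3. The interior of $M_0$ is a geodesic link complement, so is hyperbolic [Ko]. Hence any annulus component of $\Sigma\cap M_0$ is parallel to $\partial\mathcal T$ across a solid torus. Push this solid torus, with its contents, into $\mathcal T$, and return to step 2. This terminates because the number of curves drops.
4. Delete all spheres, and everything in the balls they bound.

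Steps 2–4 change $\Sigma\cap M_0$ only by deleting components. Within $M_0$, a region gains only thin neighbourhoods of discs, and balls or solid tori cut off by components of its own frontier. By Lemma 3.5 the volume gained is bounded. So every final region meets $M_0$ in a set of bounded size.

By Lemma 3.4, all but $g\,w^{O(w)}$ of the final regions are products. Discard the others. There are at most $2g$ artificial tubes; for each, discard one region meeting its interior. If nothing has been discarded, discard any one region. What remains is a union of at most $g\,w^{O(w)}$ products $F\times[0,n]$, with $F$ closed.

If $F$ is a torus, the levels lie in $M_0$, and Lemma 3.5 shows that the product contains boundedly many marked points. The same is true of each discarded region. The other products are stacks, and for suitable $D_0$ they contain at least half the marked points. ∎

A *block* of a stack $P$ is a component of $P\cap\mathcal T$ not contained in $\partial_vP$. A block missing $F_0\cup F_n$ is a whole tube.

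**Lemma 3.7.** *Suppose a block meets precisely the levels $F_a,\dots,F_b$. Then it meets each in a single neck, whose core generates its fundamental group, and it is vertical in each slab of $P_{a,b}$. If $b<n$, the two boundary curves of its neck in $F_b$ are a bounded distance apart in $\partial\mathcal T$.*

*Proof.* A block is obtained by cutting a tube along incompressible annuli, so is a solid torus. Essential simple curves in $F$ are primitive, so the cores of its necks generate its fundamental group and are isotopic in $F$. Two necks of one level are never isotopic, since pieces have negative Euler characteristic.

In each slab of $P_{a,b}$ the block is therefore bounded by two spanning annuli. These are vertical for a suitable product structure [Wa]. Finally, the two curves in $F_b$ cobound an annulus in $\partial\mathcal T\cap P_{b,b+1}$, which has bounded size. ∎

Let $\xi(F)\le3w-3$ be the number of curves in a pants decomposition of $F$. Let $\Lambda$ be a large moderate number, to be chosen in Proposition 4.7. No constant appearing before that choice depends on $\Lambda$.

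**Lemma 3.8.** *If $d\ge gD_0\Lambda^{3w}$, there are a stack $P$ and a number $\kappa\ge1$ such that*
$$\Lambda\kappa/2\le\nu(P)\le2\Lambda^{3w},$$
*and $\nu(P_{a,b})<\kappa$ whenever a block meets both $F_a$ and $F_b$.*

*Proof.* By Proposition 3.6 there are stacks with $\nu(P)\ge\Lambda^{\xi(F)+1}$. Choose one with $\xi=\xi(F)$ least, and remove slabs from one end until $\nu(P)\le2\Lambda^{\xi+1}$. Put $\kappa=2\Lambda^\xi$.

Suppose a block meets $F_a$ and $F_b$ with $\nu(P_{a,b})\ge\kappa$. Cutting $P_{a,b}$ along it gives one or two stacks with smaller $\xi$. One of them has at least $\Lambda^\xi$ marked points, contradicting minimality. ∎

## 4 Heegaard gradient and open books

Fix $P$ and $\kappa$ as in Lemma 3.8. We will find many copies of one level of $P$ which all have the same projection to $X$.

Call a tube *inner* if it is contained in $P$, and *outer* if it meets $P$ but is not contained in it. Inner tubes are not artificial, and there are $O(w)$ outer tubes. Let $P^\circ\subset M$ be the union of $P\cap M_0$ and the inner tubes. No block meets both $F_0$ and $F_n$, so each remaining block is attached to $P^\circ$ along a single annulus carrying its fundamental group. Hence $\pi_1P^\circ=\pi_1P$.

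A *sheet* is one of the $d$ covering maps $p_j\colon\mathbb H^3\to M$ obtained by preceding the quotient map by an element of $\Gamma$. The marked points are the points $p_j(x)$. A *local symmetry* is a germ of a map $p_jp_i^{-1}$. There are exactly $d$ local symmetries at each point of $M$. They can be composed, inverted and uniquely continued along paths, and they preserve $M_0$. By Lemma 2.1:

$(*)$ For $z\in M_0$, at most $w^Ce^{2r}$ local symmetries carry $z$ into a given ball of radius $r$.

**Lemma 4.1.** *For $z\in M_0$, the number of local symmetries carrying $z$ into $P_{s,u}$ differs from $\nu(P_{s,u})$ by a bounded amount.*

*Proof.* Take a shortest path in $M_0$ from $z$ to the set of marked points. Its $d$ images end at the $d$ marked points, and are also shortest paths to that set. Those which meet a given ball of radius $\mu$ therefore do so at parameters within $2\mu$ of each other. By $(*)$ there are boundedly many of them. So boundedly many of the paths meet $(F_s\cup F_u)\cap M_0$, and the others stay inside or outside $P_{s,u}$. ∎

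In particular, at most $w^C\kappa$ local symmetries carry $z$ into any one inner tube.

We now grow a subsurface from each sheet $j$ whose marked point lies in $P$. Start with a piece $Y_0\subset F_{t_0}$ at bounded distance from $p_j(x)$. Suppose we have $Y_k\subset F_{t_k}$, a connected union of pieces and of necks joining them. Call a component of $\partial Y_k$ *free* if it is not in $\partial_vP$. If there are no free curves, then $Y_k=F_{t_k}$; we call this stage *final* and put $t_{k+1}=t_k$.

Otherwise let $F_{t_{k+1}}$ be the last level meeting all the blocks which contain free curves. By Lemma 3.7, $Y_k$ is the bottom of a product $Y_k\times[t_k,t_{k+1}]$ running alongside these blocks. Say that a free curve *ends* if its block meets no later level. Choose one which ends. Form $Y_{k+1}$ from the top of the product by adding the adjacent neck, and the piece beyond it if that is not already present.

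Each step makes one more essential curve interior to the subsurface, so there are at most $3w$ steps. At stage $k$, put
$$E_j=\bigcup_{l\le k}Y_l\times[t_l,t_{l+1}].$$
This set deformation retracts to its top copy of $Y_k$. The frontier of $E_j\cap M_0$ in $M_0$ lies in the union $\partial_hE_j$ of the pieces of $F_{t_0},\dots,F_{t_{k+1}}$ contained in $E_j$. There are boundedly many such pieces, so $\partial_hE_j$ has bounded size. Each boundary curve $c$ of $Y_k$ sweeps out a possibly degenerate annulus $A_j(c)\subset E_j\cap\partial\mathcal T$, from the level where it first appeared up to $F_{t_{k+1}}$.

By Lemma 3.8, $E_j$ and the blocks it meets lie in some $P_{s,u}$ with $\nu(P_{s,u})\le w^C\kappa$. After discarding at most $w^C\kappa$ sheets near the ends of $P$, we may therefore assume:

$(**)$ Every block meeting $E_j$ is an inner tube. For each $z\in M_0$, at most $w^C\kappa$ local symmetries carry $z$ into $E_j$ or into one of these tubes.

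By Lemma 3.7, each of these tubes $T$ meets $E_j$ in boundedly many components, each carrying $\pi_1T$.

**Definition 4.2** (Matched sheets). A *frame* for sheet $j$ at stage $k$ is a $\pi_1$–surjective map $f_j\colon G\to E_j$ from a connected graph with boundedly many edges, together with a lift $\tilde f_j\colon\tilde G\to\mathbb H^3$ under $p_j$. Each edge is either *short*, mapping to a path of bounded length in $M_0$, or *long*, mapping into one inner tube. Every vertex lies on a short edge. For each boundary curve $c$ of $Y_k$ there is a designated short loop, labelled free or not, mapping to the bottom of $A_j(c)$.

A set $J$ of sheets is *matched at stage $k$* if its members have frames with the same labelled graph $G$, such that:

* all the $\tilde f_j$ are equivariant for the same homomorphism $\rho\colon\pi_1G\to\Gamma$;
* any two $\tilde f_j$ are within $\mu$ of each other on the short edges;
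* the images of the short edges are at distance more than $1$ from $(F_0\cup F_n)\cap M_0$.

Let $J$ be matched, and put $N=\mathbb H^3/\rho(\pi_1G)$. Each $p_j$ with $j\in J$ descends to a covering $p_j\colon N\to M$, and the frame determines a section $\lambda_j\colon E_j\to N$ of it. Define
$$\sigma_{ij}=p_j\lambda_i\colon E_i\to M .$$
Near each point this is a local symmetry, and for fixed $i$ that local symmetry determines $j$.

**Lemma 4.3.** *The maps $\sigma_{ij}f_i$ and $f_j$ are homotopic in $P^\circ$, by a homotopy keeping the designated loops in $\partial\mathcal T$. It lifts to a homotopy in $N$ from $\lambda_if_i$ to $\lambda_jf_j$.*

*Proof.* On short edges, take the geodesic homotopy from $\tilde f_i$ to $\tilde f_j$ and push it radially into $\Omega$. Its image under $p_j$ misses $F_0\cup F_n$, so stays in $P\cap M_0$. The two lifts of a long edge have nearby endpoints, so lie in the same tube of $\mathbb H^3$. This tube is contractible and $p_j$ maps it to an inner tube, so we extend the homotopy within it. ∎

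**Lemma 4.4.** *Fix $i\in J$, a set $S\subset M_0$ of moderate size, and boundedly many tubes. For all but a moderate multiple of $\kappa$ of the $j\in J$, the set $\sigma_{ij}(E_i)$ misses $S$, and $\sigma_{ij}(E_i-\partial_vP)$ misses the given tubes.*

*Proof.* Suppose $\sigma_{ij}(E_i)$ meets a ball of radius $\mu$ in $M_0$ with centre $z$. Try to lift a short path ending at $z$ to $E_i$. If this succeeds, the inverse of $\sigma_{ij}$ is a local symmetry carrying $z$ into $E_i$, and $(**)$ leaves at most $w^C\kappa$ choices of $j$. If it fails, a point of some piece of $\partial_hE_i$ maps into the ball. A chosen basepoint of that piece then maps within bounded distance of $z$, and $(*)$ leaves moderately many choices.

Suppose $\sigma_{ij}$ maps a component of $E_i\cap T$, with $T$ inner, into a given tube $T'$. As this component carries $\pi_1T$, the map extends to a covering $T\to T'$. A local inverse carries a chosen point of $\partial T'$ into $T$. This local symmetry and the component determine $j$, so $(**)$ applies again. ∎

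Say that $j$ is *good for $i$* if the conclusion of Lemma 4.4 holds for $S=(F_0\cup F_n)\cap M_0$ and the outer tubes. In this case $\sigma_{ij}(E_i)\subset P^\circ$, since it is connected and meets $P^\circ$ by Lemma 4.3.

To *refine* $J$ is to replace it by a subset of cardinality at least $|J|/D-D\kappa$, with $D$ moderate.

Let $c$ be a designated loop which is free and ends for every $j\in J$, and let $T_j$ be its tube in sheet $j$. The annuli $\lambda_jA_j(c)$ all lie on the boundary of a single tube $T^*\subset N$. Since $c$ generates $\pi_1T_j$, each $p_j\colon T^*\to T_j$ is an isometry. Choose a point $y_j$ on the top curve of $\lambda_jA_j(c)$. The next lemma limits how far one sheet can run past the point where another stops.

**Lemma 4.5.** *Suppose $j$ is good for $i$, and $y_j=\lambda_i(e)$ with $e\in A_i(c)$. Then $e$ is at bounded distance in $M_0$ from $\partial_hE_i$.*

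*Proof.* Write $\sigma=\sigma_{ij}$ and $z=\sigma(e)=p_j(y_j)$. By Lemma 4.3,
$$\sigma_*\pi_1(E_i,e)=\pi_1(E_j,z)\quad\text{in }\pi_1(P,z).$$
The basepoints cause no difficulty here. All the connecting paths lie in $T_j$, whose fundamental group is generated by $c\in\pi_1E_j$.

Let $Z$ be the piece across the neck from $z$. By Lemma 3.7, a path of bounded length in $\partial T_j$ joins $z$ to the far boundary of the neck. The piece $Z$ has bounded intrinsic diameter, so it contains two non-commuting loops of bounded length based there. We obtain loops $u,v$ at $z$, of bounded length in $P\cap M_0$, which freely generate a subgroup $U$ of $\pi_1P$. In the universal cover of $F$ cut along the lifts of $c$, the groups $U$ and $\pi_1(E_j,z)$ stabilize the regions on opposite sides of one lift. So $U\cap\pi_1(E_j,z)$ is trivial or cyclic.

Form a graph whose vertices are the finitely many points of $\sigma^{-1}(z)$, and whose edges are the lifts of $u$ and $v$ contained in $E_i$. Suppose the component containing $e$ has $m$ vertices. Its fundamental group embeds in $U\cap\pi_1(E_j,z)$, so it has at most $m$ edges. Hence at least $2m$ of the $4m$ lifts of $u^{\pm1},v^{\pm1}$ starting at its vertices leave $E_i$, and so meet $\partial_hE_i$.

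Different vertices give different local symmetries at every point along $u$ and $v$. These loops have bounded length and $\partial_hE_i$ has bounded size, so by $(*)$ only boundedly many lifts meet $\partial_hE_i$. Thus $m$ is bounded, and a concatenation of at most $m$ lifts joins $e$ to $\partial_hE_i$. ∎

**Lemma 4.6.** *After refining $J$, the points $y_j$ lie in a subset of $\partial T^*$ of bounded diameter.*

*Proof.* The flat torus $\partial T^*$ contains an essential curve of bounded length, so it is foliated by closed geodesics of bounded length. Let $q$ be the projection to the circle of leaves. The bottoms of the annuli $\lambda_jA_j(c)$ are close to each other, so they project into one arc $I$ of bounded length. The top of $\lambda_jA_j(c)$ projects to an arc $I_j$ of bounded length. We allow these arcs to be the whole circle.

If $I_j$ meets $I$ for a third of the $j$, we are done. If $I_j$ misses $I$, the annulus contains $q^{-1}(O_j)$, where $O_j$ is one of the two arcs between $I$ and $I_j$. So we may assume that this holds for all $j$, and that all the $O_j$ start at the same end of $I$.

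Choose $i$ with $O_i$ longest, and discard the $j$ which are not good for $i$. For each remaining $j$, either $y_j$ is at bounded distance from $y_i$, or $q(y_j)\in O_i$. In the second case Lemma 4.5 puts $p_i(y_j)$ in a bounded neighbourhood of $\partial_hE_i$, which has moderate size. So the $y_j$ lie in moderately many sets of bounded diameter, and we keep the most popular one. ∎

**Proposition 4.7.** *Given a moderate $D_1$, we may choose the moderate number $\Lambda$ so that some set $J$ with $|J|\ge D_1\kappa$ is matched at the final stage.*

*Proof.* A piece has bounded intrinsic diameter, so a shortest path tree in it gives $O(w)$ loops of bounded length generating its fundamental group. Add its boundary curves, and paths of bounded length to them. Call the result a *marking* of the piece.

Suppose each $j\in J$ has a marking, lifted under $p_j$ with its basepoint at bounded distance from one fixed point of $\Omega$. Divide its edges into steps of length $\mu/10$, and approximate the division points by a fixed net in $\mathbb H^3$. Record these approximations, the labelled graph, and the elements of $\Gamma$ corresponding to the loops. By Lemma 2.1 there are moderately many records. So after refining $J$, the lifted markings are $\mu$–close and have the same holonomy. By $(*)$, only boundedly many of them then come within distance $1$ of $(F_0\cup F_n)\cap M_0$, and we discard those. Applied to $Y_0$, with fixed point $x$, this gives a set matched at stage $0$.

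Suppose $J$ is matched at a stage $k$ which is not final. Refine so that the same designated loop $c$ is chosen in every sheet, and so that all sheets fall into the same one of the following two cases. Then apply Lemma 4.6 to $c$.

*A new piece is added.* Add a long edge which runs up $A_j(c)$ and across the neck, and attach a marking of the new piece at its end. We may reroute the long edge by any power of $c$. By Lemmas 4.6 and 3.7, we can do this so that its lift ends at bounded distance from a point independent of $j$. Now refine as above.

*The neck joins $c$ to another free curve $c'$.* Then $c'$ also ends. Refine so that it is the same designated loop for all $j$, and apply Lemma 4.6 to it too. Add a long edge running up $A_j(c)$, across the neck, and down $A_j(c')$. The holonomy $\gamma_j$ of the new generator carries a fixed lift of the tube of $c'$ to a fixed lift of the tube of $c$. On the boundaries of these lifts, fix points $y'$ and $y$ lying over the two sets given by Lemma 4.6. The tops of $A_j(c)$ and $A_j(c')$ are a bounded distance apart in $\partial T_j$. So after rerouting by a power of $c$, the distance from $y$ to $\gamma_jy'$ is bounded. By Lemma 2.1 we may refine so that $\gamma_j$ is independent of $j$.

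In either case the new set is matched at stage $k+1$. We began with at least $(\Lambda/2-w^C)\kappa$ sheets and have refined $O(w)$ times, with constants independent of $\Lambda$. So a moderate $\Lambda$ suffices. ∎

Take $J$ from Proposition 4.7, with $D_1$ large compared with the constants in Lemmas 4.1 and 4.4. Fix $i\in J$, and let $F_*\subset E_i$ be its final level.

**Lemma 4.8.** *If $j$ is good for $i$, then $\sigma_{ij}$ maps $F_*$ homeomorphically to a properly embedded surface in $P$ isotopic to a level.*

*Proof.* Since $E_j$ contains a level, it carries $\pi_1P^\circ$, so $\lambda_j$ extends over $P^\circ$. Both $\lambda_j\sigma_{ij}$ and $\lambda_i$ are lifts of $\sigma_{ij}$ under $p_j$. They agree on the frame by Lemma 4.3, so they are equal. As $\lambda_i$ is injective, so is $\sigma_{ij}$.

By Lemma 4.3, each $\sigma_{ij}A_i(c)$ is joined to $\partial_vP$ within $P\cap\partial\mathcal T$, so lies in $\partial_vP$. By goodness the interior of $F_*$ maps to the interior of $P$. Lemma 4.3 also shows that $\pi_1F_*\to\pi_1P$ is onto. It is therefore an isomorphism, since free groups and surface groups are Hopfian. So the image is isotopic to a level [Wa]. ∎

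*Proof of Theorem 1.1.* Choose $C$ so large that the hypothesis implies $d\ge gD_0\Lambda^{3w}$.

By Lemma 4.4 there are good $j,j'$ such that $F_*$, $\sigma_{ij}F_*$ and $\sigma_{ij'}F_*$ are pairwise disjoint. Transport the upward coorientation of $F_*$ to all three. On two of them, say $F'$ and $F''$, it points towards the same end of $P$. These cobound a product $Q\subset P^\circ$, and local symmetries identify $F'$ with $F''$. Gluing gives a surface bundle $L$, possibly with boundary, and a local isometry $L\to X$.

The part of $L$ over $X_0$ is a cover of $X_0$ of degree $\nu(Q)\le2\Lambda^{3w}$. Since the orbifold group of $X_0$ surjects onto $\Gamma$, the image of $\pi_1L$ has index at most $\nu(Q)$. It normalizes the image of $\pi_1F$.

Let $\hat L\cong F\times\mathbb R$ be the infinite cyclic cover of $L$, with deck transformation $\tau$. The inclusion of $Q$ in $\hat L$ is a homotopy equivalence. So its inclusion in $M$ extends to a lift $\iota\colon\hat L\to M$ of the map to $X$. Let $\mathcal B$ be the union of the tubes and cusps of $M$ which meet $\partial_vP$, and let $B$ consist of the cores of these tubes. Then $\iota(\partial\hat L)\subset\partial\mathcal B$.

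We claim that $\iota$ maps the interior of $\hat L$ into $M-\mathcal B$. Otherwise some component $\hat T$ of $\iota^{-1}(M-\operatorname{int}M_0)$ in the interior of $\hat L$ covers a component $\mathcal B_0$ of $\mathcal B$. Some translate of $\hat T$ meets $Q$, and so covers an inner tube $T$. The latter covering is an isometry, because each component of $Q\cap T$ carries $\pi_1T$: it is all of $T$, or contains an essential simple curve of $F'$ or $F''$. Thus $T$ covers $\mathcal B_0$ by local symmetries. It follows that at most $w^C\kappa$ local symmetries carry any given point of $M_0$ into $\partial\mathcal B_0$.

On the other hand, choose a basepoint on each of the at most $2w$ components of $\partial F_*$. By Lemma 4.8, for every good $j$ the map $\sigma_{ij}$ carries one of them into $\partial\mathcal B_0$. This contradicts the choice of $D_1$, and proves the claim.

As $\hat L$ is complete, $\iota$ is a covering of $M_B=M-\operatorname{int}\mathcal B$. The map $\hat L\to X$ has at most $d$ lifts, so $\iota\tau^k=\iota$ for some $k\ge1$. Hence the bundle $L_k=\hat L/\tau^k$ is a finite cover of $M_B$, and the embedded surface $F'$ lifts to a fiber. The other components of its preimage are incompressible, have negative Euler characteristic and miss this fiber, so they are fibers too. The complement of $F'$ is therefore covered by products, and consists of $I$–bundles [He1, Theorem 10.6]. This proves (1). If $B$ is empty, then $L$, with its cusps attached, covers $X$ with degree $\nu(Q)$. This completes (3).

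It remains to prove (2). Let $\delta$ be the degree of $L_k\to M_B$. Counting points over the marked points gives $k\,\nu(Q)=\delta d$. Let $m$ be a flat geodesic meridian of a tube of $\mathcal B$, of length $|m|$. A component of its preimage in $L_k$ has length at most $\delta|m|$. Since the curves of $\partial F'$ are not meridians, this component crosses all $k$ copies of $F'$.

Choose a basepoint $z$ on each component of $\partial F'$. Each crossing is at bounded distance in $\partial L_k$ from one of the points $\tau^az$. For fixed $z$ and $0\le a<k$ these points are distinct and have the same image in $X$. By Lemma 2.1, a flat disc of bounded radius contains boundedly many of them. Hence $k\le w^C\delta|m|$, that is,
$$|m|\ \ge\ \frac{d}{w^C\,\nu(Q)} .$$

If the tube has radius $r$, then $|m|=2\pi\sinh r$. Its boundary carries a non-meridional essential curve of bounded length, so the length of its core times $\cosh r$ is bounded. The core therefore has length at most $w^C\nu(Q)/d$. Since $\nu(Q)$ is moderate, enlarging $C$ gives (2). ∎
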